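# Deligne–Lusztig restriction of Gelfand–Graev modules: a proof of the Bonnafé–Rouquier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Deligne–Lusztig restriction of an integral Gelfand–Graev module to any $F$-stable Levi subgroup is a shifted Gelfand–Graev module. Bonnafé and Rouquier conjectured this in 2005. It was known for Harish-Chandra restriction and for restriction to tori. We make no assumption on the characteristic $p$, the size of the field, the centre, or the prime $\ell\ne p$. In particular, we remove all hypotheses from the Digne–Lehrer–Michel theorem on Gelfand–Graev characters.

## 1. Introduction

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, and let $F$ be an endomorphism of $G$ some power of which is a Frobenius map. Fix an $F$-stable Borel subgroup $B=TU$, with $T$ an $F$-stable maximal torus. Let $W$ be the Weyl group, and write $|w|$ for the length of $w\in W$.

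For a prime $\ell\neq p$, let $K$ be a sufficiently large finite extension of $\mathbb Q_\ell$, with ring of integers $\mathcal O$ and residue field $k$. Ordinary characters take values in $\overline{\mathbb Q}$, which we embed in each $\overline{\mathbb Q}_\ell$.

Let $U'$ be the product of the non-simple positive root subgroups, so that $U/U'$ is the product of the simple root subgroups $U_\alpha$. A linear character $\psi$ of $U^F$ is *regular* if it factors through $(U/U')^F$ and is nontrivial on $(\prod_{\alpha\in\omega}U_\alpha)^F$ for each $F$-orbit $\omega$ of simple roots. Put
$$e_\psi=|U^F|^{-1}\sum_{u\in U^F}\psi(u)^{-1}u .$$
The projective module $\Gamma_\psi=\mathcal OG^Fe_\psi$ is called a *Gelfand–Graev module*.

Let $P=LV$ be a parabolic subgroup with $F$-stable Levi complement $L$ and unipotent radical $V$. Put
$$Y_V=\{gV\in G/V: g^{-1}F(g)\in V\cdot F(V)\}.$$
Deligne–Lusztig restriction is the functor ${}^*\mathcal R^G_{L\subset P}=R\mathrm{Hom}_{\mathcal OG^F}(R\Gamma_c(Y_V,\mathcal O),-)$.

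**Conjecture** (Bonnafé–Rouquier [BR2, Conj. 2.3]). *The complex ${}^*\mathcal R^G_{L\subset P}\Gamma_\psi$ is a Gelfand–Graev module of $L^F$, shifted by $\dim Y_V$.*

### Previously known results

* The conjecture holds when $P$ is $F$-stable (Rodier; see [BR2, Thm. 2.1]).
* Bonnafé and Rouquier [BR2] proved it for Coxeter varieties, and Dudas [Du] whenever $L$ is a torus. Eteve [E1, E3] gave sheaf-theoretic proofs of Dudas's theorem.
* Digne, Lehrer and Michel proved the corresponding identity of virtual characters when $Z(L)$ is connected [DLM1, Prop. 5.4]. They also proved it when $F$ is a Frobenius map over $\mathbb F_q$ with $p$ good and $q$ large [DLM2, Thm. 3.7]. Bonnafé [Bo] identified the resulting character for $p$ almost good and $q$ large; see [BK, Thm. 2.3].

The proofs for disconnected centre use Lusztig's comparison of Deligne–Lusztig induction with induction of character sheaves, which still requires large $q$ [Ge]. We use neither that comparison nor the recently established independence of the parabolic [GRV] and Mackey formula [Co].

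### New results

We treat a larger class of varieties, as in [BDR]. Let $\mathbf V=(V_0,\dots,V_m)$, with $m\geq1$, be unipotent radicals of parabolic subgroups with Levi complement $L$, such that $V_m=F(V_0)$. Put
$$Y_{\mathbf V}=\Big\{(g_iV_i)\in\prod_{i=0}^m G/V_i:\ g_{i-1}^{-1}g_i\in V_{i-1}V_i,\ \ g_mV_m=F(g_0V_0)\Big\},$$
$$d=\sum_{i=1}^m\dim V_{i-1}/(V_{i-1}\cap V_i).$$
The group $G^F$ acts on the left, and $L^F$ acts freely on the right. For $m=1$ we recover $Y_V$ and $d=\dim Y_V$.

**Theorem A.** *For every regular $\psi$ there is a regular character $\psi_L$ for $L$, independent of $\ell$, such that for every $\ell\ne p$*
$$e_\psi R\Gamma_c(Y_{\mathbf V},\mathcal O)\cong e_{\psi_L}\mathcal OL^F[-d]$$
*in the derived category of right $\mathcal OL^F$-modules. In particular, the conjecture is true.*

Dualizing gives ${}^*\mathcal R^G_{L\subset P}\Gamma_\psi\cong\Gamma_{\psi_L}[d]$ in cohomological conventions. The shift is printed as $[-d]$ in [BR2]; as explained there, it expresses that the $\psi$-part of $H^*_c(Y_V)$ lies in degree $d$.

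**Corollary B.**

1. *The Lusztig restriction of a Gelfand–Graev character is always $(-1)^d$ times a Gelfand–Graev character.*
2. *For $\Lambda\in\{K,\mathcal O,k\}$ and any $\Lambda L^F$-module $M$,*
$$e_\psi\big(R\Gamma_c(Y_{\mathbf V},\Lambda)\otimes^{\mathbb L}_{\Lambda L^F}M\big)\cong e_{\psi_L}M[-d].$$
3. *The generalized Curtis homomorphism $e_\psi KG^Fe_\psi\to e_{\psi_L}KL^Fe_{\psi_L}$ is defined over $\mathcal O$.*

Part 3 is Conjecture 2(a) of Bonnafé and Kessar [BK], who proved it for tori and for $\ell\nmid|W|$. Further cases follow from the description of these algebras in [LS].

Disconnected centres are handled by a local–global characterization. If $S$ is an $F$-stable maximal torus of type $v\in W$, put $\varepsilon_S=(-1)^{|v|}$. Let $R_S(\theta)$ denote the Deligne–Lusztig characters.

**Theorem C.** *A character $\gamma$ of $G^F$ is a Gelfand–Graev character if and only if*

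* *(i) $\langle\gamma,R_S(\theta)\rangle=\varepsilon_S$ for all pairs $(S,\theta)$, and*
* *(ii) for every prime $\ell\ne p$, $\gamma$ is the character of a projective $\mathcal OG^F$-module.*

The module $\Gamma_{\psi_L}$ in Theorem A is determined by formula (6) below. The conjecture does not require comparing it with Bonnafé's explicit recipe [Bo], and we do not make that comparison in the new cases.

### Method

The starting point is the mechanism used by Bezrukavnikov and Deshpande to describe the bi-Whittaker category. Whittaker sheaves on $G/U$ are supported on the big cell, so they amount to sheaves on $T$, and the Hecke action on them can be computed in $SL_2$ [BD, Lemma 1.5 and §4].

In §2 we twist this mechanism by $F$. This computes the Whittaker cohomology of the variety attached to any word in $W$, reduced or not. It then remains to recover a complex of $L^F$-modules from its pairings with tori. We recover its degree in §3 and its isomorphism class in §4. The latter step uses all primes $\ell\ne p$ simultaneously.

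### Conventions

Modules are finitely generated, and Tate twists are ignored. We use the following standard facts for a finite group $H$; see [DL, §3] and [BR1, §3] for the first two.

* If $H$ acts on a variety with stabilizers of order prime to $\ell$, then $R\Gamma_c$ is a perfect complex of $\mathcal OH$-modules, compatible with change of coefficients.
* For free actions, $R\Gamma_c$ turns $\times_H$ into $\otimes^{\mathbb L}_{\mathcal OH}$.
* Projective $\mathcal OH$-modules are determined by their characters.

The character of a right module is the trace of the right action. Thus $\dim(M\otimes_{KH}M')=\langle\chi_M,\chi_{M'}\rangle$, and $e_\psi\mathcal OG^F$ has the same character as $\Gamma_\psi$.

## 2. The big cell

Let $\mathbf n=(n_1,\dots,n_m)$ be a sequence in $N_G(T)$, with images $w_i\in W$. Put $w=w_1\cdots w_m$ and $|\mathbf n|=\sum|w_i|$, and define
$$Y(\mathbf n)=\{(x_0,\dots,x_m)\in(G/U)^{m+1}:\ x_{i-1}^{-1}x_i=Un_iU,\ \ x_m=F(x_0)\}.$$
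The group $G^F$ acts on the left. An element $t\in T^{wF}$ acts on the right by $x_i\mapsto x_i\cdot(w_1\cdots w_i)^{-1}(t)$.

Two operations preserve $Y(\mathbf n)$ up to equivariant isomorphism. We may split an entry into two factors whose lengths add. We may also replace $(n_it,n_{i+1})$ by $(n_i,tn_{i+1})$ for $t\in T$.

**Theorem 2.1.** *As complexes of right $\mathcal OT^{wF}$-modules,*
$$e_\psi R\Gamma_c(Y(\mathbf n),\mathcal O)\cong\mathcal OT^{wF}[-|\mathbf n|].$$

The case $m=1$ is Dudas's theorem.

*Proof.* For each simple root choose a root homomorphism $SL_2\to G$, and let $\dot s$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put $r=|\mathbf n|$. By the operations above, we may assume that our variety is
$$Y=\{(x_0,\dots,x_r):\ x_{i-1}^{-1}x_i=U\dot s_iU,\ \ x_rc=F(x_0)\},$$
where $c\in T$ and $s_i$ is the reflection in a simple root $\alpha_i$.

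*Step 1: the Whittaker sheaf.* The Lang map $u\mapsto u^{-1}F(u)$ is a $U^F$-torsor over $U$. Let $\mathcal L$ be the $e_\psi$-part of the direct image of $\mathcal O$. It is pulled back from the analogous rank one sheaf on the commutative group $U/U'$. Hence it is multiplicative and conjugation invariant, and $F^*\mathcal L\cong\mathcal L$.

Suppose $\mathcal L$ were trivial on a simple root subgroup. Then it would be trivial on every subgroup in the same $F$-orbit, and hence on their product in $U/U'$. This contradicts the regularity of $\psi$, since Lang coverings are connected. So $\mathcal L$ restricts to a nontrivial Artin–Schreier sheaf on each simple root subgroup.

Let
$$Z=\{(x_0,\dots,x_r,u)\in(G/U)^{r+1}\times U:\ x_{i-1}^{-1}x_i=U\dot s_iU,\ \ x_rc=uF(x_0)\}.$$
The map $U\times Y\to Z$ given by $(z,y)\mapsto(z^{-1}y,\,z^{-1}F(z))$ is the pullback of the Lang torsor along $u:Z\to U$. Here $U^F$ acts diagonally on $U\times Y$. With $N=\dim U$, we get $T^{wF}$-equivariant isomorphisms
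$$R\Gamma_c(Z,u^*\mathcal L)\cong e_\psi R\Gamma_c(U\times Y,\mathcal O)\cong e_\psi R\Gamma_c(Y,\mathcal O)[-2N].\tag{1}$$

*Step 2: only the big cell contributes.* Choose an $F$-fixed representative $\dot w_0$ of the longest element, and put $\Omega=U\dot w_0TU/U$.

A point outside $\Omega$ has stabilizer in $U$ conjugate under $U$ to $U\cap{}^yU$, for some $y\ne w_0$. The latter group contains a simple root subgroup. So the stabilizer contains a subgroup $R\cong\mathbb G_a$ with $R\Gamma_c(R,\mathcal L)=0$.

Let $Z_i\subset Z$ be the locus where $x_i$ is the first of $x_0,\dots,x_r$ outside $\Omega$. Let $\Phi$ be a fibre of the projection from $Z_i$ to the coordinates $(x_0,\dots,x_i)$. Choose $R$ as above fixing $x_i$. It acts on $\Phi$ by left multiplication on $(x_{i+1},\dots,x_r,u)$.

The automorphism $(z,\phi)\mapsto(z,z\phi)$ of $R\times\Phi$ and the multiplicativity of $\mathcal L$ give
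$$R\Gamma_c(\Phi,u^*\mathcal L)[-2]\cong R\Gamma_c(R,\mathcal L)\otimes^{\mathbb L}R\Gamma_c(\Phi,u^*\mathcal L)=0 .$$
By proper base change, $R\Gamma_c(Z_i,u^*\mathcal L)=0$. We may therefore replace $Z$ in (1) by the $T^{wF}$-stable open subset $Z^\circ$ on which every $x_i$ lies in $\Omega$.

*Step 3: the rank one computation.* On $Z^\circ$, write uniquely $x_i=u_i\dot w_0t_iU$ with $u_i\in U$ and $t_i\in T$. Put $z_i=u_{i-1}^{-1}u_i$. For a simple root $\alpha$ with reflection $s$, the opposite unipotent group meets $BsB$ in $U_{-\alpha}\smallsetminus\{1\}$. Moreover, for $a\neq0$,
$$\begin{pmatrix}1&0\\a&1\end{pmatrix}=\begin{pmatrix}1&a^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}\begin{pmatrix}1&a^{-1}\\0&1\end{pmatrix}.$$
Write $x_{-\alpha}(a)$ for the image of the left side in $G$. The condition $x_{i-1}^{-1}x_i=U\dot s_iU$ then says that, for a unique $a_i\in\mathbb G_m$,
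$$z_i=\dot w_0\,x_{-\alpha_i}(a_i)\,\dot w_0^{-1},\qquad t_i=\alpha_i^\vee(a_i)^{-1}s_i(t_{i-1}).$$
Thus $t_r=\mu(a)\,w^{-1}(t_0)$ for a homomorphism $\mu:\mathbb G_m^r\to T$. The last condition defining $Z$ becomes
$$t_rc=F(t_0),\qquad u=u_0z_1\cdots z_rF(u_0)^{-1}.$$
Hence $Z^\circ\cong U\times D$, where $u_0$ is the coordinate on $U$ and
$$D=\{(t,a)\in T\times\mathbb G_m^r:\ F(t)\,w^{-1}(t)^{-1}=c\,\mu(a)\}.$$
By Lang's theorem, $D\to\mathbb G_m^r$ is a $T^{wF}$-torsor.

The contributions of $u_0$ and $F(u_0)^{-1}$ to $u^*\mathcal L$ cancel, and each $z_i$ lies in a simple root subgroup. So $u^*\mathcal L$ is pulled back from an external product $\mathcal A=\mathcal A_1\boxtimes\dots\boxtimes\mathcal A_r$ of nontrivial Artin–Schreier sheaves in the variables $a_i$. Now (1) gives
$$e_\psi R\Gamma_c(Y,\mathcal O)\cong R\Gamma_c(D,\mathcal A).$$

*Step 4: Gauss sums.* This complex is perfect over $\mathcal OT^{wF}$. Let $\theta:T^{wF}\to k^\times$ be a character. Since $|T^{wF}|$ is prime to $p$, the corresponding local system on $\mathbb G_m^r$ is an external product of Kummer sheaves $\mathcal K_i$. Therefore
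$$R\Gamma_c(D,\mathcal A)\otimes^{\mathbb L}_{\mathcal OT^{wF}}k_\theta\cong\bigotimes_{i=1}^r R\Gamma_c(\mathbb G_m,\mathcal A_i\otimes\mathcal K_i).$$
Each sheaf on the right has rank one, is tame at $0$, and has Swan conductor $1$ at $\infty$. Its $H^0_c$ and $H^2_c$ vanish, and $\dim H^1_c=1$ by the Grothendieck–Ogg–Shafarevich formula. So the right side is $k[-r]$.

The ring $\mathcal OT^{wF}$ is a product of local rings whose residue fields are the $k_\theta$. The theorem follows from Nakayama's lemma. ∎

## 3. Tori detect cohomological degree

For $v\in W$ choose a representative $\dot v$. The variety $Y(\dot v)$ is a $T^{vF}$-torsor over the Deligne–Lusztig variety $X(v)\subset G/B$, which is smooth of pure dimension $|v|$. By Lang's theorem, $Y(\dot v)$ does not depend on $\dot v$ up to equivariant isomorphism. For $\theta:T^{vF}\to k^\times$, put
$$\Delta_v=R\Gamma_c(Y(\dot v),k)[|v|],\qquad \nabla_v=R\Gamma(Y(\dot v),k)[|v|],\qquad \Delta_{v,\theta}=\Delta_v\otimes^{\mathbb L}_{kT^{vF}}k_\theta .$$
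In this section, an unadorned $\otimes$ means $\otimes^{\mathbb L}_{kG^F}$.

The complex $\Delta_v$ is an iterated extension of the $\Delta_{v,\theta}$. Consequently, for a right module $E$, we have $E\otimes\Delta_v=0$ if and only if $E\otimes\Delta_{v,\theta}=0$ for all $\theta$.

Eteve [E2] and Zhu [Zh] showed that Deligne–Lusztig complexes generate the two halves of the standard $t$-structure. In [E4] this is used to reduce a different vanishing statement to tori. We prove the variant we need from classical results, using the minimal-length idea of [BR1, §8].

**Lemma 3.1.** *The following hold in $D^b(kG^F)$.*

*(a) Suppose that $Un_1U\cdots Un_mU$ meets only cells $ByB$ with $|y|<e$. Then $R\Gamma_c(Y(\mathbf n),k)$ is a finite iterated extension of shifts of complexes $\Delta_{y,\theta}$ with $|y|<e$.*

*(b) The cone of $\Delta_v\to\nabla_v$ is a finite iterated extension of complexes $\Delta_{y,\theta}[j]$ with $|y|<|v|$ and $j\ge0$.*

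*Proof.* Let $\pi:Y(\mathbf n)\to G/B$ send a point to $x_0B$. We claim that the restrictions of $R^a\pi_!k$ and $R^a\pi_*k$ to each $X(y)$ are, $G^F$-equivariantly, local systems associated with the torsor $Y(\dot y)$ and some $kT^{yF}$-modules.

Let $\mathcal B=\{(b,b')\in B\times B:b'\in F(b)U\}$ act on $G$ by $x\mapsto bxb'^{-1}$. The Lang map induces a smooth $G^F$-invariant morphism
$$\lambda:G/B\to[\mathcal B\backslash G].$$
Let $O(\mathbf n)=Un_1U\times^U\cdots\times^UUn_mU$. Then $\pi$ is the base change along $\lambda$ of the representable morphism
$$[(U\times U)\backslash O(\mathbf n)]\to[\mathcal B\backslash G]$$
given by multiplication. By proper and smooth base change, our sheaves are pulled back from $[\mathcal B\backslash G]$.

By Lang's theorem, the $\mathcal B$-orbits are the Bruhat cells. The stabilizer of $\dot y$ is $T^{yF}\ltimes(U\cap{}^yU)$, with component group $T^{yF}$. The corresponding torsor over $[\mathcal B\backslash ByB]$ is $[(U\times U)\backslash U\dot yU]$, and it pulls back to $Y(\dot y)$. This proves the claim.

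We now filter by strata, by cohomology sheaves, and by composition series of $kT^{yF}$-modules. Applied to $R\pi_!k$, this gives (a).

For (b), take $\mathbf n=(\dot v)$. Since $G/B$ is proper and $Y(\dot v)\to X(v)$ is finite, the cone is
$$R\Gamma\big(\overline{X(v)}\smallsetminus X(v),\,R\pi_*k\big)[|v|].$$
The restriction of $R^a\pi_*k$ to $X(y)$ contributes terms $\Delta_{y,\theta}[|v|-|y|-a]$.

The morphism $\pi$ is affine, because $U\dot vU\to G$ is affine. By Artin's theorem, the support of $R^a\pi_*k$ has dimension at most $|v|-a$. By the claim, its restriction to $X(y)$ is therefore zero unless $|y|\le|v|-a$. ∎

We need three classical results.

* **(R1)** The regular character of $G^F$ is a rational linear combination of the virtual characters of the complexes $R\Gamma_c(Y(\dot v),K)$ [DL, 7.5].
* **(R2)** Any $v\in W$ can be brought to an element of minimal length in its $F$-conjugacy class by moves $v\mapsto svF(s)$, with $s$ simple, that do not increase length (Geck–Pfeiffer, Geck–Kim–Pfeiffer, He; see [HN]).
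* **(R3)** If $v$ has minimal length in its $F$-conjugacy class, then $X(v)$ is affine (Orlik–Rapoport, He; see [BR3]).

Suppose that $X(v)$ is affine. Artin vanishing and Poincaré duality give $\nabla_v\in D^{\le0}$ and $\Delta_v\in D^{\ge0}$. Since $\Delta_v$ is perfect and $kG^F$ is self-injective, $\Delta_v$ is represented by a bounded complex of projectives in degrees $\ge0$. Thus, on bounded complexes,
$$-\otimes\Delta_v\ \text{ preserves }D^{\ge0},\qquad -\otimes\nabla_v\ \text{ preserves }D^{\le0}.\tag{2}$$

**Lemma 3.2.** *For every simple right $kG^F$-module $E$, there is $v\in W$ such that $X(v)$ is affine and*
$$H^0(E\otimes\Delta_v)\cong H^0(E\otimes\nabla_v)\ne0 .$$

*Proof.* By (R1), the class of $kG^F$ is a rational combination of the classes of the $\Delta_v$ in the Grothendieck group of projective modules. Taking Euler characteristics shows that $E\otimes\Delta_v\neq0$ for some $v$. Choose such a $v$ of least length $e$.

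Suppose that $v'=svF(s)\ne v$ and $|v'|\le e$. By the exchange condition, $|sv|<e$ or $|vF(s)|<e$. In either case $\{v,v'\}=\{sz,\,zF(s)\}$ for some $z$ of length $e-1$.

Consider the cyclic shift
$$Y(\dot s,\dot z)\to Y(\dot z,F(\dot s)),\qquad (x_0,x_1,Fx_0)\mapsto(x_1,Fx_0,Fx_1).$$
It is a $G^F$-equivariant universal homeomorphism, since any two successive shifts compose to $F$. One of these two varieties is $Y(\dot v)$.

If $|v'|<e$, then Lemma 3.1(a) applies to the other variety and gives $E\otimes\Delta_v=0$, a contradiction. So $|v'|=e$, the other variety is $Y(\dot v')$, and $\Delta_{v'}\cong\Delta_v$.

By (R2) and (R3), we may therefore assume that $X(v)$ is affine. Lemma 3.1(b) and the minimality of $e$ give $E\otimes\Delta_v\cong E\otimes\nabla_v$. By (2), this nonzero complex is concentrated in degree $0$. ∎

**Proposition 3.3.** *Let $C$ be a perfect complex of right $kG^F$-modules. If every $C\otimes\Delta_{v,\theta}$ is concentrated in degree $0$, then $C$ is a projective module placed in degree $0$.*

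*Proof.* Every $C\otimes\Delta_v$ is concentrated in degree $0$. By Lemma 3.1(b), every $C\otimes\nabla_v$ lies in $D^{\le0}$. Assume $C\neq0$, and let $a$ and $b$ be the least and greatest degrees in which $C$ has cohomology.

Choose a simple submodule $E\subset H^a(C)$, and take $v$ as in Lemma 3.2. The cone of $E[-a]\to C$ lies in $D^{\ge a}$. By (2), the nonzero space $H^0(E\otimes\Delta_v)$ injects into $H^a(C\otimes\Delta_v)$. Hence $a=0$.

Next choose a simple quotient $E$ of $H^b(C)$, and a corresponding $v$. The fibre of $C\to E[-b]$ lies in $D^{\le b}$. By (2), $H^b(C\otimes\nabla_v)$ surjects onto $H^0(E\otimes\nabla_v)\ne0$. Hence $b\le0$.

So $C$ is a module of finite projective dimension over a self-injective algebra, and is therefore projective. ∎

## 4. Proof of Theorem C

Gelfand–Graev characters satisfy (i) by Theorem 2.1, and they clearly satisfy (ii). Conversely, let $\gamma$ satisfy (i) and (ii). Fix a regular $\psi$, and let $\Gamma$ be the character of $\Gamma_\psi$.

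Choose a regular embedding $G\subset\tilde G$ [GM, §1.7]. Thus $F$ extends to $\tilde G$, the centre of $\tilde G$ is connected, and the derived groups agree. Put
$$H=G^F,\qquad \tilde H=\tilde G^F,\qquad A=\tilde H/H .$$
The group $A$ is abelian of order prime to $p$. Its elements have representatives in the maximal torus $TZ(\tilde G)$, so $A$ permutes the Gelfand–Graev characters of $H$. It suffices to find $a\in A$ with $\gamma={}^a\Gamma$.

The restriction to $H$ of a Deligne–Lusztig character $R_S(\theta)$ of $\tilde H$ is the Deligne–Lusztig character of the restricted pair. For $\zeta\in\mathrm{Irr}(A)$ we have $\zeta R_S(\theta)=R_S(\zeta\theta)$. We also use the following description of $\tilde\Gamma=\mathrm{Ind}_H^{\tilde H}\Gamma$ ([DL, Thm. 10.7]; see also [Ca, Ch. 8]).

* **(R4)** The character $\tilde\Gamma$ is multiplicity-free. Its irreducible constituents $\chi_x$ are indexed by the geometric conjugacy classes $x$ of pairs $(S,\theta)$ in $\tilde G$. Each $\chi_x$ is a linear combination of Deligne–Lusztig characters. The product $\langle\chi_x,R_S(\theta)\rangle$ equals $\varepsilon_S$ if $(S,\theta)\in x$, and is $0$ otherwise.

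Write $\chi(S,\theta)=\chi_x$ for $(S,\theta)\in x$. Since $\zeta\tilde\Gamma=\tilde\Gamma$, we have $\zeta\chi(S,\theta)=\chi(S,\zeta\theta)$. By the definition of geometric conjugacy, $\chi(S,1)$ is independent of $S$, and
$$\chi(S,\theta)=\chi(S,\theta')\ \Longrightarrow\ \chi(S,\theta^n)=\chi(S,\theta'^{\,n})\quad\text{for all }n\in\mathbb Z.\tag{3}$$

*Step 1: $\mathrm{Ind}_H^{\tilde H}\gamma=\tilde\Gamma$.* By (i) and Frobenius reciprocity, these two characters have the same scalar products with all Deligne–Lusztig characters. By (R4), $\mathrm{Ind}\,\gamma$ contains each $\chi_x$ once. By (R1), it has the same degree as $\tilde\Gamma$. Since it is a genuine character, it equals $\tilde\Gamma$.

*Step 2: a family of cosets.* Let $\chi$ be an irreducible constituent of $\tilde\Gamma$. Then
$$\langle\mathrm{Res}\,\chi,\gamma\rangle=\langle\mathrm{Res}\,\chi,\Gamma\rangle=1.$$
By Clifford theory, $\mathrm{Res}\,\chi$ is the multiplicity-free sum of an $A$-orbit in $\mathrm{Irr}(H)$. Exactly one member $\gamma_\chi$ of this orbit occurs in $\gamma$, and exactly one member $\Gamma_\chi$ occurs in $\Gamma$. Both occur with multiplicity one, and all constituents of $\gamma$ and $\Gamma$ arise in this way.

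Let $I(\chi)\subset A$ be the stabilizer of $\Gamma_\chi$. The set
$$c(\chi)=\{a\in A:\gamma_\chi={}^a\Gamma_\chi\}$$
is a coset of $I(\chi)$. We must show that all these cosets have a common element.

Since $\chi$ is induced from the preimage of $I(\chi)$, every $\zeta\in\mathrm{Irr}(A)$ trivial on $I(\chi)$ fixes $\chi$. The number of $\zeta$ fixing $\chi$ is $\langle\mathrm{Res}\,\chi,\mathrm{Res}\,\chi\rangle=[A:I(\chi)]$. Hence
$$I(\chi)=\bigcap_{\zeta\chi=\chi}\ker\zeta.\tag{4}$$

*Step 3: information from one prime.* Fix $\ell\ne p$, and decompose $e_\psi\mathcal O\tilde H=\bigoplus_j\tilde P_j$ into indecomposable modules. Call constituents of $\tilde\Gamma$ *$\ell$-linked* if they occur in the same $\tilde P_j$. This is an equivalence relation, because $\tilde\Gamma$ is multiplicity-free.

**(a)** *If $\theta'\theta^{-1}$ has $\ell$-power order, then $\chi(S,\theta)$ and $\chi(S,\theta')$ are $\ell$-linked.*

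Let $S$ have type $v$. Theorem 2.1 for $\tilde G$ gives
$$\mathcal OS^F\cong\bigoplus_j\tilde P_j\otimes_{\mathcal O\tilde H}R\Gamma_c(Y_{\tilde G}(\dot v),\mathcal O)[|v|].$$
Each summand is a sum of blocks of the commutative ring $\mathcal OS^F$. By (R4), $\theta$ occurs in the $j$-th summand exactly when $\chi(S,\theta)$ occurs in $\tilde P_j$. Since $\theta$ and $\theta'$ lie in the same block, (a) follows.

**(b)** *The cosets $c(\chi)$, for $\chi$ in one $\ell$-linkage class, have a common element.*

Let the class correspond to $\tilde P_j$. By (ii), there is a projective right module $Q$ with character $\gamma$. By Step 1, both $Q$ and $e_\psi\mathcal OH$ induce to $e_\psi\mathcal O\tilde H$.

By the Krull–Schmidt theorem, there are indecomposable summands $P_1$ of $Q$ and $P_2$ of $e_\psi\mathcal OH$ such that $\tilde P_j$ is a summand of both $\mathrm{Ind}\,P_1$ and $\mathrm{Ind}\,P_2$. An indecomposable summand of $\mathrm{Res}\,\tilde P_j$ is then conjugate to both $P_1$ and $P_2$. So $P_1\cong{}^aP_2$ for some $a\in A$.

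If $\chi$ occurs in $\tilde P_j$, Frobenius reciprocity shows that $\gamma_\chi$ occurs in $P_1$ and $\Gamma_\chi$ occurs in $P_2$. Thus ${}^a\Gamma_\chi$ occurs in $P_1$, and must equal $\gamma_\chi$. This proves (b).

*Step 4: combining the primes.* Write $A=\prod_\ell A_\ell$ as the product of its Sylow subgroups. Each coset decomposes as $c(\chi)=\prod_\ell c(\chi)_\ell$. It therefore suffices to fix $\ell\neq p$ and find an element common to all $c(\chi)_\ell$.

By (a), all $\chi(S,\theta)$ with $\theta$ of $\ell$-power order are $\ell$-linked to the single character $\chi(S,1)$. By (b), some $a_\ell\in A_\ell$ lies in $c(\chi)_\ell$ for all these characters.

We show that $a_\ell\in c(\chi)_\ell$ for every $\chi=\chi(S,\theta)$, by induction on the number of primes other than $\ell$ dividing the order of $\theta$. Let $r$ be such a prime. Then $r\ne p$, since $|S^F|$ is prime to $p$. Let $\theta'$ be the prime-to-$r$ part of $\theta$, and put $\chi'=\chi(S,\theta')$. By induction, $a_\ell\in c(\chi')_\ell$.

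Suppose that $\zeta\in\mathrm{Irr}(A)$ has $\ell$-power order and fixes $\chi$. Choose $n$ congruent to $0$ modulo the $r$-part of $|\tilde H|$, and to $1$ modulo its prime-to-$r$ part. Applying (3) to $\chi(S,\zeta\theta)=\chi(S,\theta)$ shows that $\zeta$ fixes $\chi'$. By (4),
$$I(\chi')_\ell\subset I(\chi)_\ell .$$
Now apply (a) and (b) at the prime $r$. They give $c(\chi')\cap c(\chi)\ne\varnothing$. Together with the inclusion of stabilizers, this yields $c(\chi')_\ell\subset c(\chi)_\ell$, which completes the induction.

The element $a=\prod_\ell a_\ell$ satisfies $\gamma={}^a\Gamma$. ∎

## 5. Proofs of Theorem A and Corollary B

Fix an $F$-stable Borel subgroup $T_LU_L$ of $L$, with $T_L$ an $F$-stable maximal torus. Let $v$ be an element of the Weyl group of $L$, with length $|v|$ computed in that group. Let $Y_L(\dot v)$ be the corresponding variety for $L$. The next lemma is Lusztig's transitivity argument, written for chains.

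**Lemma 5.1.** *There are a sequence $\mathbf n$ in $N_G(T)$ with $|\mathbf n|=d+|v|$ and an isomorphism*
$$Y_{\mathbf V}\times_{L^F}Y_L(\dot v)\cong Y(\mathbf n).$$
*It is equivariant for $G^F$ and for an isomorphism $T_L^{vF}\cong T^{wF}$.*

*Proof.* The groups $U_i=U_LV_i$ are unipotent radicals of Borel subgroups of $G$ containing $T_L$, and $U_m=F(U_0)$. Put
$$Y'=\{(h_iU_i)_{0\le i\le m}:\ h_{i-1}^{-1}h_i\in U_{i-1}U_i,\ \ h_m^{-1}F(h_0)\in U_m\dot vU_m\},$$
$$\hat Y=\{((h_iV_i),x):\ x\in U_L\dot vU_L,\ \ h_{i-1}^{-1}h_i\in V_{i-1}V_i,\ \ F(h_0V_0)=h_mxV_m\}.$$
We have $U_{i-1}\cap U_i=U_L(V_{i-1}\cap V_i)$ and $U_m\dot vU_m\cong U_L\dot vU_L\times V_m$. So a point of $Y'$, together with a lift $h_0V_0$ of its first coordinate, determines successively the $h_iV_i$ and $x$. Thus $\hat Y\to Y'$ is a $U_L$-torsor.

On the other hand, the map
$$Y_{\mathbf V}\times\{l\in L:l^{-1}F(l)\in U_L\dot vU_L\}\to\hat Y,\qquad((g_iV_i),l)\mapsto((g_ilV_i),\,l^{-1}F(l))$$
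is the pullback of the Lang torsor of $L$ along $x$. Dividing by $L^F$ and $U_L$ identifies $Y_{\mathbf V}\times_{L^F}Y_L(\dot v)$ with $Y'$.

Choose $b_i\in G$ conjugating $(T,U)$ to $(T_L,U_i)$, with $b_m=F(b_0)$. Setting $x_i=h_ib_iU$ identifies $Y'$ with $Y(\mathbf n)$, where
$$\mathbf n=(b_0^{-1}b_1,\ \dots,\ b_{m-1}^{-1}b_m,\ b_m^{-1}\dot vb_m).$$
The first $m$ entries have lengths $\dim U_{i-1}/(U_{i-1}\cap U_i)=\dim V_{i-1}/(V_{i-1}\cap V_i)$. The last has length $|v|$, since $\dot v$ normalizes $V_m$. The torus actions correspond under $t\mapsto b_0^{-1}tb_0$. ∎

*Proof of Theorem A.* Let $C=e_\psi R\Gamma_c(Y_{\mathbf V},\mathcal O)[d]$. It is a perfect complex of right $\mathcal OL^F$-modules. By Lemma 5.1, the Künneth formula and Theorem 2.1,
$$C\otimes^{\mathbb L}_{\mathcal OL^F}R\Gamma_c(Y_L(\dot v),\mathcal O)[|v|]\cong\mathcal OT_L^{vF}\tag{5}$$
for every $v$.

Tensoring (5) with the modules $k_\theta$ shows that $C\otimes^{\mathbb L}_{\mathcal O}k$ satisfies the hypothesis of Proposition 3.3 for $L$. It is therefore a projective module in degree $0$. A minimal complex of projectives representing $C$ remains minimal after reduction to $k$. So $C$ is itself a projective module $Q$ in degree $0$.

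The character of $Q$ is
$$\gamma(l)=\frac{(-1)^d}{|U^F|}\sum_{u\in U^F}\psi(u)^{-1}\sum_i(-1)^i\,\mathrm{Tr}\big((u,l),H^i_c(Y_{\mathbf V},K)\big).\tag{6}$$
The inner sums are integers independent of $\ell$ [DL, Prop. 3.3]. Hence $\gamma$ is independent of $\ell$. The preceding argument applies to every $\ell\ne p$, so $\gamma$ satisfies condition (ii) of Theorem C for $L$. Tensoring (5) with the characters $T_L^{vF}\to K^\times$ gives condition (i).

By Theorem C, $\gamma$ is the character of $e_{\psi_L}\mathcal OL^F$ for some regular $\psi_L$, which can be chosen independently of $\ell$. Both modules are projective, so $Q\cong e_{\psi_L}\mathcal OL^F$.

Finally, for $m=1$, Frobenius reciprocity gives
$${}^*\mathcal R^G_{L\subset P}\Gamma_\psi\cong R\mathrm{Hom}_{\mathcal O}\big(e_\psi R\Gamma_c(Y_V,\mathcal O),\mathcal O\big)\cong\Gamma_{\psi_L}[d].\qquad∎$$

*Proof of Corollary B.* Part 1 follows by taking characters, and part 2 by tensoring with $M$.

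For part 3 we argue as in [BK, Thm. 2.7]. The left action of $e_\psi\mathcal OG^Fe_\psi$ on $Q=e_\psi H^d_c(Y_V,\mathcal O)$ gives a homomorphism
$$e_\psi\mathcal OG^Fe_\psi\to\mathrm{End}_{\mathcal OL^F}(Q)\cong e_{\psi_L}\mathcal OL^Fe_{\psi_L}.$$
For a rational Lusztig series of $L^F$ with label $s$, let $\chi_s^L$ be the constituent of $\Gamma_{\psi_L}$ in that series. Let $\chi^G_s$ be the constituent of $\Gamma_\psi$ in the corresponding series of $G^F$. The Curtis homomorphism is characterized by pulling back the Hecke algebra character of $\chi_s^L$ to that of $\chi_s^G$, for every $s$.

Let $M$ afford $\chi_s^L$. By part 2, the line $Q\otimes_{\mathcal OL^F}M$ is the $e_\psi$-part of the unique constituent common to $R^G_{L\subset P}\chi_s^L$ and $\Gamma_\psi$. This constituent is $\chi_s^G$, since Lusztig induction preserves rational series [Bo, Thm. 11.10]. So our homomorphism becomes the Curtis homomorphism over $K$.

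Integrality does not depend on which Gelfand–Graev module of $L^F$ is used to define the target. Indeed, diagonal automorphisms permute these modules transitively and preserve rational series. ∎
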